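\documentclass[prd,twocolumn,amsmath,amssymb,nofootinbib]{revtex4}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\nn}{\nonumber}
\newcommand{\e}{\epsilon}
\newcommand{\thb}{\bar\theta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}

\begin{document}

\title{Gedanken experiments with back reaction and a sharp Third Law for Kerr black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider axisymmetric gedanken experiments in which matter spins a black hole up to an exactly extremal Kerr solution of mass $M$ in finite time, keeping the full nonlinear back reaction. The outcome is controlled by the largest angular momentum per unit rest mass, $\ell$, carried by the matter. For every $\ell>2M/\sqrt3$ we construct smooth Einstein--Vlasov solutions in which an arbitrarily light ring makes a nearly extremal black hole extremal, while distorting its horizon arbitrarily little. For $\ell<2M/\sqrt3$ we prove that no process of sufficiently small distortion can do so. For $\ell\le M/\sqrt6$ the prohibition holds for processes of any strength and duration, provided that the horizon generators meet no caustic.
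\end{abstract}
\pacs{04.70.Bw, 04.70.Dy, 04.20.Ex}
\maketitle

\section{Introduction}

A Kerr black hole of mass $M$ and angular momentum $J$ obeys $|J|\le M^2$ (we set $G=c=1$). At equality it is extremal: its surface gravity vanishes and its horizon has area $A=8\pi|J|$. The third law of black hole mechanics asserts that reasonable matter cannot bring a black hole to this state in a finite advanced time \cite{BCH,Israel}.

Following Ref.~\cite{JS}, Chirco, Liberati and Sotiriou \cite{CLS} observed that test body kinematics allows a nearly extremal black hole to be made exactly extremal. They argued that the third law survives, because an adiabatic absorption of the body would take infinitely long. This leaves open what happens when the absorption is not adiabatic. The second order analysis of Sorce and Wald \cite{SW} forbids overspinning, but does not exclude reaching extremality.

It is now known that the law fails in general. Kehle and Unger formed extremal Reissner--Nordstr\"om black holes from charged scalar fields \cite{KU1} and from charged Vlasov matter \cite{KU2}. Vacuum counterexamples were found numerically in five dimensions \cite{CGRS}, and Czimek \cite{Czimek} has constructed extremal Kerr black holes from non-axisymmetric gravitational waves. Turiaci and Wu \cite{TW} have described the last step to extremality within an effective theory of the near-horizon throat. In the other direction, Reall proved a third law for Reissner--Nordstr\"om black holes when the charge of the matter is locally bounded by its mass \cite{Reall}. Related laws hold for supersymmetric anti-de Sitter black holes \cite{MR} and for the BTZ black hole \cite{MRS}. None of these laws covers Kerr, which is not supersymmetric.

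By Ref.~\cite{Czimek}, no condition on the matter alone can protect Kerr. In axisymmetry, however, gravitational waves carry no angular momentum, and one can ask which kinds of matter are able to reach extremality. We answer this question for small bodies, and give a bound for large ones.

We consider smooth solutions of $G_{ab}=8\pi T_{ab}$ with an axial Killing field $\eta$, and write $X=\eta\cdot\eta$. For future null vectors $k,n$ orthogonal to $\eta$, with $k\cdot n=-1$, we require
\begin{gather}
T_{kk}\ge0,\qquad T_{kn}\ge0,\nn\\
\Big(\frac1{\ell^2}+\frac1X\Big)T_{k\eta}^2\le 2\,T_{kk}T_{kn}. \label{cond}
\end{gather}
Here $T_{k\eta}=T_{ab}k^a\eta^b$, and so on, and the last inequality is imposed off the axis. As we check in Sec.~\ref{law}, Eq.~(\ref{cond}) holds for particles whose angular momentum per unit rest mass is at most $\ell$.

By an \emph{absorbing horizon} we mean a smooth, immersed, axisymmetric null hypersurface $\cH\simeq[0,1]\times S^2$, bounded by axisymmetric spacelike spheres $S_0$ in the past and $S_*$ in the future. We require $S_*$ to be a section of constant advanced time of the horizon of an extremal Kerr region of mass $M$, with $\cH$ running along the generators of that horizon. Generators may cross, but they may not meet a caustic. The \emph{distortion} of $\cH$ is the least $\delta$ such that the metric $\gamma$ of every section obeys $e^{-\delta}\gamma_*\le\gamma\le e^{\delta}\gamma_*$, where sections are identified along generators.

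The initial black hole enters through the condition
\be
\thb\ge0\quad\text{on }S_0, \label{past}
\ee
where $\thb$ is the ingoing null expansion. This holds when the generators can be traced back to the past horizon of the initial black hole, on which $\thb=0$. Tracing them back that far without caustics is the usual setting of the physical process first law \cite{AMV}. With
\be
\ell_*=2M/\sqrt3,
\ee
our results are the following.

\medskip\noindent
{\bf Theorem 1.} \emph{Let $\ell>\ell_*$. For all small $\e>0$ there are smooth, axisymmetric, two-ended asymptotically flat data for the Einstein--Vlasov system, with particles of unit mass and $|p\cdot\eta|\le\ell$, with these properties. The matter lies in a compact shell and has rest mass $O(\e)$. Inside the shell the data are exactly those of a subextremal Kerr black hole, and reach outside its horizon. Outside the shell they are exactly those of extremal Kerr with mass $M$, and reach inside its future horizon. In the development, this horizon extends to the past as an absorbing horizon which satisfies Eq.~(\ref{past}), and $\delta\to0$ as $\e\to0$.}

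\medskip\noindent
{\bf Theorem 2.} \emph{No absorbing horizon satisfies both Eq.~(\ref{cond}) and Eq.~(\ref{past}) if}
\be
\ell\le\max\big\{\ell_*e^{-2\delta},\;M/\sqrt6\big\}. \label{main}
\ee
\emph{Moreover, if Eq.~(\ref{cond}) holds with $\ell\le M/\sqrt6$, no smooth axisymmetric outgoing null hypersurface joins $S_*$ to a Boyer--Lindquist sphere of a Kerr exterior region, or to the vertex of a light cone.}

\medskip
Thus $\ell_*$ is the exact threshold for processes of small distortion. The second part of Theorem 2 excludes, for such matter, the axisymmetric versions of the gluing constructions in Refs.~\cite{KU1,KU3,Czimek}. The number $\ell_*$ is familiar from geodesic motion. It is the specific angular momentum of the innermost stable circular orbit of extremal Kerr, at which Bardeen's accretion process ends \cite{Bardeen}, and it separates bounded from unbounded geodesics in the throat \cite{KL,CD}.

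We first carry out the experiment of Theorem 1. We then turn to the absorption process in general and prove Theorem 2.

\section{Spinning a Kerr black hole to extremality with a ring of matter}\label{spin}

We set $M=1$ in this section. The mechanism is the one identified in Ref.~\cite{TW}: matter whose effective charge in the throat exceeds its mass can cancel the temperature of the black hole. Our task is to realize it in an exact four-dimensional solution.

\emph{The throat.} With $x=\cos\vartheta$, the near-horizon limit of extremal Kerr is \cite{BH}
\begin{align}
g_0={}&(1+x^2)\big(-y^2dv^2+2\,dv\,dy+d\vartheta^2\big)\nn\\
&+\frac{4\sin^2\vartheta}{1+x^2}\,(d\varphi+y\,dv)^2 , \label{nhek}
\end{align}
where $-\partial_y$ is future directed. Its Killing fields are spanned by $\eta=\partial_\varphi$ and
\be
\xi_q=q\,\partial_v-(q'y+q'')\,\partial_y+q'\,\partial_\varphi ,
\ee
where $q(v)$ is a polynomial of degree at most two.\footnote{There are no others, even locally. The Weyl tensor is of type D and its invariants determine $x$. Hence Killing fields preserve $x$, and the isotropy at a generic point consists at most of a boost.} On these polynomials the form
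\be
\la h,q\ra=h'q'-hq''-h''q
\ee
is independent of $v$ and nondegenerate, and $\la h,h\ra$ is the discriminant of $h$.

We need Kerr metrics close to $g_0$. In ingoing coordinates, the solution with mass $M_\e$ and $a=J/M_\e$ is
\begin{align}
g={}&-\frac\Delta\Gamma(dV-a\sin^2\!\vartheta\,d\Phi)^2+2\,dr\,(dV-a\sin^2\!\vartheta\,d\Phi)\nn\\
&+\Gamma d\vartheta^2+\frac{\sin^2\vartheta}{\Gamma}\big[(r^2+a^2)d\Phi-a\,dV\big]^2, \label{kerr}
\end{align}
with $\Gamma=r^2+a^2x^2$ and $\Delta=(r-r_+)(r-r_-)$. Let $h$ be either a positive constant or $h=\beta v$ with $\beta>0$. Fix the parameters by $J=1+\e j$ and $r_+-r_-=2\e h'$. Then $M_\e$ and $a$ are smooth in $\e$, and both equal $1+\e j/2+O(\e^2)$. Substitute
\begin{gather}
r=r_++\e hy,\qquad dV=\frac{r_+^2+a^2}{\e h}\,dv,\nn\\
\Phi=\varphi+\frac{aV}{r_+^2+a^2}.
\end{gather}
With $\Theta=(r_+^2+a^2x^2)\,dv-\e ha\sin^2\!\vartheta\,d\varphi$, this gives
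\begin{align}
g={}&-\frac{y^2}{\Gamma}\Theta^2+2\,dy\,\Theta+\Gamma d\vartheta^2\nn\\
&+\frac{2\e h'y}{\Gamma}\,\Theta\,\big[(r+r_+)y\,dv+a\sin^2\!\vartheta\,d\varphi\big]\nn\\
&+\frac{\sin^2\vartheta}{\Gamma}\big[(r^2+a^2)d\varphi+a(r+r_+)y\,dv\big]^2. \label{family}
\end{align}
The metric (\ref{family}) is smooth in $\e$ and equals $g_0$ at $\e=0$. It is also smooth across $h=0$, which is the past horizon. For constant $h$ it is extremal, with future horizon $y=0$.

Now let $h$ be a quadratic with $h''>0$, discriminant $\beta^2>0$ and larger root $v_0$. To the right of the smaller root, put $u=(v-v_0)/[1+h''(v-v_0)/2\beta]$. The map
\be
(v,y,\varphi)\mapsto\Big(u,\ \frac{y-u''/u'}{u'},\ \varphi+\log u'\Big)
\ee
is an isometry of $g_0$, and $hu'=\beta u$. We use it to pull back the family (\ref{family}) belonging to $\beta v$. The result is a subextremal Kerr metric with past horizon $v=v_0$.

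We call all these families $g[h,j]$. In each of them $r=M_\e+\e(hy+h')$, and the spheres of constant $(v,y)$ have area $4\pi(r^2+a^2)+O(\e^2)$, that is,
\be
A=8\pi\big[1+\e\,(j+hy+h')\big]+O(\e^2). \label{area}
\ee

\emph{Charges.} We use the following standard facts \cite{IW,SW}. To a Killing field $\xi$ of a vacuum metric and a perturbation $\dot g$ there is associated a surface integral $H_\xi$, linear in $\xi$ and $\dot g$. On a spacelike slice with future unit normal $U$, bounded by two spheres,
\be
H_\xi^{\rm outer}-H_\xi^{\rm inner}=\int\dot T_{ab}\,\xi^aU^b\,d\Sigma, \label{IWid}
\ee
where $8\pi\dot T_{ab}$ is the linearized Einstein tensor. One has $H_\eta=-\dot J$. If $\xi$ vanishes on a sphere, and is there a unit boost which is future directed on the outer side, then $H_\xi=\dot A/8\pi$ on that sphere.

Let $\dot g$ be the $\e$-derivative of $g[h,j]$ at $\e=0$. Its charges do not depend on the sphere, by Eq.~(\ref{IWid}). For $q=(v-\bar v)-\bar y(v-\bar v)^2/2$, the field $\xi_q-\eta$ is the unit boost about the sphere $(\bar v,\bar y)$. Equation~(\ref{area}) then gives $H_{\xi_q}=h(\bar v)\bar y+h'(\bar v)=\la h,q\ra$. These polynomials span all quadratics, so
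\be
H_\eta=-j,\qquad H_{\xi_q}=\la h,q\ra\quad\text{for all }q. \label{charges}
\ee

\emph{The ring.} For particles, the right side of Eq.~(\ref{IWid}) is the sum of $-p\cdot\xi$. Choose $L$ with $2/\sqrt3<L<\ell$. Consider a particle of unit mass at $v=y=x=0$, with $p_\vartheta=0$, $p_y=1$ and $p_\varphi=L$. The mass shell condition gives $p_v=-(4+L^2)/8$, and therefore
\be
-p\cdot\xi_q=\frac{4+L^2}{8}\,q(0)-Lq'(0)+q''(0)=\la\alpha-h_0,q\ra ,
\ee
where $\alpha$ is any constant and
\be
h_0=1+\alpha+Lv+\frac{4+L^2}{16}\,v^2 .
\ee
So the particle accounts for the difference in charges between an extremal exterior, with $h=\alpha>0$, and an interior with $h=h_0$. The discriminant is
\be
\la h_0,h_0\ra=\frac34L^2-1-\alpha\Big(1+\frac{L^2}4\Big). \label{disc}
\ee
Since $L>2/\sqrt3$, we can fix $\alpha>0$ so that this is positive. The interior is then subextremal, and both roots of $h_0$ are negative.

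We now turn this balance of charges into initial data. Fix $v_-$ between the two roots, and fix $0<v_1<1$ so that $-v_1$ lies to the right of both. Let
\be
\Sigma=\{y=c\,(v-1),\ v_-\le v\le2\}.
\ee
For small $c>0$ we have $y^2<2c$ on $\Sigma$, so $\Sigma$ is spacelike. The shell is $W=\Sigma\cap\{|v|\le v_1\}$, and ``outer'' means larger $v$. We move the particle to $(v,y)=(0,-c)$. We then smear it into a smooth axisymmetric distribution $F_1\ge0$ of total number one, compactly supported over the interior of $W$ and in $|p_\varphi|<\ell$. For small $c$ and a narrow ring, its charges are as close as we wish to those above.

\emph{The constraints.} For data $Z=(\gamma,K)$, let $\cC(Z)=(\mu,P)$ be the energy and momentum densities defined by the constraint equations. Let $D\cC$ be the linearization at the data $(\gamma_0,K_0)$ of $g_0$, and let $\cT_1$ be the densities of $F_1$. We shall solve the constraints to first order, and absorb the remainder in a thin gas of slow particles.

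To describe the gas, take a smooth nonzero $F_0(|p|)\ge0$ supported in $|p|\le\ell/3$. Given $(\mu,P)$, the distribution
\be
F_0(|p|)\,(c_1\mu+c_2P\cdot p) \label{gas}
\ee
has exactly these densities if $c_1^{-1}=\int F_0\sqrt{1+|p|^2}\,d^3p$ and $c_2^{-1}=\frac13\int F_0|p|^2d^3p$. It is nonnegative provided that
\be
|P|\le u_0\,\mu,\qquad u_0=3c_1/(c_2\ell). \label{cone}
\ee
Near $g_0$ we have $X<9$, so its particles obey $|p\cdot\eta|\le\ell$.

The gas must switch off smoothly at the edges of $W$. Let $B=\exp[-1/(v_1^2-v^2)]$ on $W$, and $B=0$ elsewhere. Take any vacuum data smoothly close to $(\gamma_0,K_0)$, and replace $\gamma$ by $e^{-2tB}\gamma$, with $0<t\le1$, keeping $K$. The conformal transformation law of the scalar curvature gives
\begin{align}
\mu&=\frac{t}{4\pi}\,e^{2tB}B''|dv|^2+O\big(tB+t|B'|\big),\nn\\
P&=O\big(tB+t|B'|\big). \label{edge}
\end{align}
At the edges $B''>0$ and $(B+|B'|)/B''\to0$. Hence $\mu>0$ and $|P|\le u_0\mu/2$ in two collars of fixed width, and the same is true of $D\cC(-2B\gamma_0,0)$. Using a cutoff inside the collars, we interpolate between this last pair and $(\mu,P)=(1,0)$. This produces a smooth axisymmetric $\cT_0$, equal to $D\cC(-2B\gamma_0,0)$ near the edges, with $\mu>0$ and $|P|\le u_0\mu/2$ in the interior of $W$.

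For $\nu>0$, define $h$ and $j$ by requiring that $\cT_1+\nu\cT_0$ have charges $\la\alpha-h,q\ra$ for $\xi_q$ and $j$ for $\eta$. We fix $c$, the width of the ring and $\nu$, in this order, so small that $h$ is close to $h_0$. Then $h$ has positive discriminant $\beta^2$, and its larger root $v_0$ lies in $(v_-,-v_1)$. Also $hy+h'>\beta$ on $W$, which places the shell outside the horizon of $g[h,j]$.

Let $Z_{\rm in}$ and $Z_{\rm out}$ be the data induced on $\Sigma$ by $g[h,j]$ and $g[\alpha,0]$. Let $\chi(v)$ rise from $0$ to $1$ within the interior of $W$. The source
\begin{align}
\cT_1+\nu\cT_0-D\cC\big[&(1-\chi)\dot Z_{\rm in}+\chi\dot Z_{\rm out}\nn\\
&+\nu(-2B\gamma_0,0)\big] \label{source}
\end{align}
has compact support in the interior of $W$. By Eqs.~(\ref{IWid}) and (\ref{charges}), all its charges vanish.

We now use the following theorem of Corvino and Chru\'sciel--Delay \cite{Corvino,ChD}, in the form given in Ref.~\cite{Hintz}, Proposition 2.1 and Theorem 3.1. On a connected vacuum data set, a smooth compactly supported source whose charges vanish for every Killing field of the development equals $D\cC(\dot Z)$ for some smooth compactly supported $\dot Z$. We apply this to the source (\ref{source}) in the interior of $W$, and average $\dot Z$ over rotations.

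Our data are
\be
(1-\chi)Z_{\rm in}+\chi Z_{\rm out}+\e\dot Z,
\ee
with the metric then multiplied by $e^{-2\e\nu B}$. Subtract from their densities those of $\e F_1$, computed in the new metric. The remainder is $\e\nu\cT_0+O(\e^2)$, so for small $\e$ it obeys Eq.~(\ref{cone}) on any fixed compact subset of the interior of $W$. In fixed neighborhoods of the edges $\chi$ is constant and $\dot Z$ and $F_1$ vanish, so there Eq.~(\ref{cone}) follows from Eq.~(\ref{edge}) with $t=\e\nu$. Adding the gas (\ref{gas}) to $\e F_1$ therefore solves the Einstein--Vlasov constraints exactly. The solution is smooth, and is exactly Kerr on each side of $W$.

Both ends of $\Sigma$ can be continued to infinity within the Kerr solutions. Indeed, each end is a graph $r=G(V)$ in a chart (\ref{kerr}), with $V$ increasing towards the end. Such a graph is spacelike when
\be
\Delta-2(r^2+a^2)G'+a^2\sin^2\!\vartheta\,G'^2<0 .
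\ee
This condition is convex in $G'$ and holds for $G'=1$, which gives an asymptotically flat slice. We can thus interpolate to $G'=1$.

\emph{Evolution.} The data have a smooth axisymmetric maximal development \cite{CB,Ringstrom}, in which $p\cdot\eta$ is conserved. The sphere $S_*=\Sigma\cap\{v=1\}$ lies on the extremal horizon. Outside $S_*$ and to the future of the slice, the solution is exactly extremal Kerr.

As $\e\to0$ the data on $\Sigma$ converge smoothly to those of $g_0$. For $g_0$, the compact set $\{v_0\le v\le1,\ c(v-1)\le y\le0\}$ lies in the interior of the domain of dependence of $\Sigma$. By Cauchy stability \cite{Ringstrom}, the metrics converge to $g_0$ near this set, with any fixed number of derivatives, in suitable coordinates.

Follow two null hypersurfaces into the past: the outgoing one from $S_*$, and the ingoing one from $\Sigma\cap\{v=v_0\}$. They converge to $y=0$ and $v=v_0$, respectively. For small $\e$ they are therefore free of caustics and meet transversally in a sphere $S_0$. The second hypersurface starts on the past horizon of the subextremal black hole, where $\thb=0$. By the Raychaudhuri equation and the null energy condition, $\thb$ cannot decrease towards the past along it. Hence Eq.~(\ref{past}) holds. Finally, all sections of $y=0$ have the same metric in $g_0$, so $\delta\to0$. This proves Theorem 1.

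\section{Matter absorption and the Third Law}\label{law}

We now consider an arbitrary absorbing horizon. No expansion in a small parameter is made in this section, and no intermediate state is assumed to be stationary.

\emph{The matter condition.} For a particle of mass $m$ with $|p\cdot\eta|\le\ell m$, the mass shell condition gives
\be
2(p\cdot k)(p\cdot n)\ge m^2+\frac{(p\cdot\eta)^2}{X}\ge\Big(\frac1{\ell^2}+\frac1X\Big)(p\cdot\eta)^2 .
\ee
Multiplying by $(p\cdot k)^2$ gives Eq.~(\ref{cond}) for $T_{ab}=p_ap_b$. By the Cauchy--Schwarz inequality the condition is preserved under sums, so it holds for dust and for Vlasov matter.

It also holds for a complex scalar field $\Psi\propto e^{iI\varphi}$ of inverse Compton length $m$, with $\ell=|I|/m$. In that case $T_{kk}=2|k(\Psi)|^2$, $|T_{k\eta}|\le2|I\Psi\,k(\Psi)|$ and $T_{kn}\ge(m^2+I^2/X)|\Psi|^2$.

\emph{The final section.} We use three properties of $S_*$. Its outgoing expansion $\theta$ vanishes, it has $A_*=8\pi|J_*|=8\pi M^2$, and $\thb<0$ on it.

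To check the last property, note that in the metric (\ref{kerr}) the ingoing null normal is a positive multiple of $-\partial_r$, plus multiples of $\eta$ and of the horizon generator with axisymmetric coefficients. The extra terms do not change the area element. That element is $[(r^2+a^2)^2-\Delta a^2\sin^2\vartheta]^{1/2}\sin\vartheta\,d\vartheta\,d\Phi$. It increases with $r$ at the extremal horizon, where $\Delta=\partial_r\Delta=0$.

Label the generators by $z=\cos\vartheta$ on $S_*$ and by an azimuth. Let $s$ be the affine parameter with $s=0$ on $S_0$ and $s=1$ on $S_*$. Write the area element of a section as $dA=\rho^2(s,z)\,dA_*$, with $\rho>0$ and $\rho(1,z)=1$. For any affine parameter $\lambda$ with tangent $k$, the Raychaudhuri equation gives
\be
-\rho_{\lambda\lambda}\ge4\pi T_{kk}\,\rho\ge0 . \label{ray}
\ee
Since $\rho_\lambda=0$ on $S_*$, the function $\rho$ is concave and nondecreasing along each generator. We define
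\begin{gather}
b=\min_\cH\rho^2\in(0,1],\qquad R^2=\max_\cH X,\nn\\
Y=(\ell^{-2}+R^{-2})^{-1}.
\end{gather}
Equation~(\ref{cond}) then implies $T_{k\eta}^2\le2Y\,T_{kk}T_{kn}$.

\emph{A foliation.} On any axisymmetric section, let $x\in[-1,1]$ be the area coordinate, so that $dA=(A/4\pi)\,dx\,d\varphi$. We claim that there are an affine generator $k$ and a smooth foliation $S_v$, $0\le v\le1$, running from $S_0$ to $S_*$, such that
\be
\partial_v=f\,k,\qquad f=1+x^2, \label{flow}
\ee
where $x$ is the area coordinate of $S_v$ itself.

Given a continuous function $x(v,z)$ with $|x|\le1$, define
\begin{align}
\psi(z)&=\int_0^1(1+x^2)\,dv,\nn\\
s(v,z)&=\frac1{\psi(z)}\int_0^v(1+x^2)\,dv',\nn\\
\tilde x(v,z)&=-1+2\,\frac{\int_{-1}^z\rho^2(s(v,z'),z')\,dz'}{\int_{-1}^1\rho^2(s(v,z'),z')\,dz'} .
\end{align}
The map $x\mapsto\tilde x$ is continuous in the supremum norm, and $|\tilde x|\le1$. Since $0<\partial_vs\le2$, the functions $\tilde x$ are Lipschitz in $(v,z)$ with a constant that depends only on $\rho$. Schauder's theorem thus provides a fixed point. If $x$ is $C^m$, then so are $s$ and $\partial_vs$, and $\tilde x$ is $C^{m+1}$. The fixed point is therefore smooth. The sections $s=s(v,z)$ and the generator $k=\psi^{-1}\partial_s$ satisfy Eq.~(\ref{flow}), with $1\le\psi\le2$.

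\emph{The ingoing expansion.} Let $n$ be the ingoing null normal of $S_v$ with $k\cdot n=-1$, let $\thb$ be its expansion, and set
\be
N(v)=-\int_{S_v}\thb\,dA .
\ee
Let $D$ be the derivative on $S_v$, $K_G$ the Gauss curvature, and $\omega_A=-n_b\nabla_Ak^b$ the normal connection. Since $k$ is affine, the standard variation formula \cite{BF} reads
\begin{align}
\partial_v\thb={}&D^2f+2\,\omega\cdot Df\nn\\
&+f\big(|\omega|^2+D\cdot\omega-K_G+8\pi T_{kn}-\theta\thb\big).
\end{align}
The last term cancels against $\partial_v\,dA=f\theta\,dA$. Integrating by parts,
\be
N'=\int_{S_v}\big(fK_G-f|\omega|^2-\omega\cdot Df-8\pi fT_{kn}\big)dA. \label{Nprime}
\ee

Put $w=\omega(\eta)$. The Komar angular momentum of $S_v$ and its flux law give
\begin{align}
8\pi|J|&=\Big|\int_{S_v}w\,dA\Big|,\nn\\
|J'|&\le\int_{S_v}f\,|T_{k\eta}|\,dA. \label{komar}
\end{align}
Since $Df$ is orthogonal to $\eta$, completing the square in the other component of $\omega$ yields
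\be
-f|\omega|^2-\omega\cdot Df\le\frac{|Df|^2}{4f}-\frac{fw^2}{X}. \label{square}
\ee

With $r_A^2=A/4\pi$, the metric of $S_v$ can be written as $r_A^4\,dx^2/X+X\,d\varphi^2$, so that $K_G=-X_{xx}/2r_A^4$. Regularity at the poles $x=\pm1$ requires $X=0$ and $X_x=\mp2r_A^2$. For $f=1+x^2$, two integrations by parts give
\be
\int fK_G\,dA=8\pi-\int\frac{X}{r_A^4}\,dA ,
\ee
while $|Df|^2/4f=x^2X/(fr_A^4)$. The geometric terms in Eq.~(\ref{Nprime}) are therefore at most
\be
8\pi-\int\Big(\frac{X}{fr_A^4}+\frac{fw^2}{X}\Big)dA\le8\pi-\frac2{r_A^2}\int|w|\,dA .
\ee
Using Eq.~(\ref{komar}), we arrive at
\be
\frac{N'}{8\pi}\le1-\frac{8\pi|J|}{A}-\int_{S_v}fT_{kn}\,dA. \label{key}
\ee

The step (\ref{square}), and the use of a test function adapted to the extremal throat, come from the proofs of $A\ge8\pi|J|$ for stable marginally trapped surfaces \cite{DR,JRD}. Here the sections need not be marginally trapped or stable. The foliation (\ref{flow}) makes the test function the lapse, so that no error term arises from its dependence on time.

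\emph{Angular momentum against focusing.} Let $\cA(v)=A/A_*\in[b,1]$. We have $1/\cA\ge2-\cA$, and Eq.~(\ref{komar}) bounds $|J|$ from below in terms of $|J_*|=M^2$. Thus
\be
\frac{8\pi|J|}{A}-1\ge1-\cA-\frac{2-b}{M^2}\int_v^1\!dv'\!\int_{S_{v'}}\!f|T_{k\eta}|\,dA .
\ee
We insert this in Eq.~(\ref{key}) and integrate over $v$. With $t=(2-b)v/M^2$, the result is
\begin{align}
\frac{N(0)-N(1)}{8\pi}\ge{}&\int_0^1(1-\cA)\,dv\nn\\
&+\int_0^1\!dv\!\int_{S_v}\!f\big(T_{kn}-t|T_{k\eta}|\big)dA. \label{balance}
\end{align}
The matter condition gives
\be
T_{kn}-t|T_{k\eta}|\ge-\tfrac12Yt^2\,T_{kk}. \label{amgm}
\ee
It remains to show that the focusing caused by $T_{kk}$ produces enough area to pay for this term.

On a generator, let $\lambda$ be the affine parameter of $k$ which vanishes on $S_0$. Then $d\lambda=f\,dv$, so $v_\lambda\le1$ and $v\le\lambda$. By concavity, and because $\rho(0)\ge\sqrt b\ge\sqrt b\,\rho$,
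\be
v\rho_\lambda\le\lambda\rho_\lambda\le\rho-\rho(0)\le(1-\sqrt b)\,\rho .
\ee
Multiply Eq.~(\ref{ray}) by $v^2\rho$ and integrate by parts. The boundary terms vanish, since $v=0$ on $S_0$ and $\rho_\lambda=0$ on $S_*$. Hence
\begin{align}
4\pi\!\int v^2T_{kk}\,\rho^2d\lambda&\le\int\big(2vv_\lambda\rho\rho_\lambda+v^2\rho_\lambda^2\big)d\lambda\nn\\
&\le(3-\sqrt b)\int v\rho\rho_\lambda\,d\lambda\nn\\
&=\frac{3-\sqrt b}{2}\int_0^1(1-\rho^2)\,dv. \label{focus}
\end{align}
We integrate this over the generators, using $\int(1-\rho^2)\,dA_*=8\pi M^2(1-\cA)$. Together with Eqs.~(\ref{balance}) and (\ref{amgm}), it gives
\be
N(0)-N(1)\ge8\pi\Big(1-\frac{C(b)Y}{M^2}\Big)\int_0^1(1-\cA)\,dv, \label{final}
\ee
where
\be
C(b)=\tfrac12(2-b)^2(3-\sqrt b)
\ee
decreases from $C(0)=6$ to $C(1)=1$.

Now $N(1)>0$, whereas Eq.~(\ref{past}) would imply $N(0)\le0$. So Eq.~(\ref{past}) is impossible whenever
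\be
\frac{M^2}{\ell^2}+\frac{M^2}{R^2}\ge C(b). \label{crit}
\ee
If $\ell\le M/\sqrt6$, this holds for all $b$ and $R$. If the distortion is $\delta$, then $b\ge e^{-\delta}$ and hence $C(b)\le e^{9\delta/4}$. Also $R^2\le4M^2e^\delta$, because $X\le4M^2$ on $S_*$. For $\ell\le\ell_*e^{-2\delta}$, the left side of Eq.~(\ref{crit}) is then at least
\be
\tfrac34e^{4\delta}+\tfrac14e^{-\delta}\ge e^{11\delta/4}\ge C(b),
\ee
by convexity of the exponential. This proves the first part of Theorem 2.

\emph{Starting from a vertex or from a Kerr sphere.} Let $\ell\le M/\sqrt6$, and suppose that a caustic-free light cone joins its vertex to $S_*$. Let $s$ now run from $0$ at the vertex to $1$ on $S_*$, and take $S_0=\{s=s_0\}$ with $s_0\to0$. Since $1\le\psi\le2$, the quantity $N(1)$ stays above a positive constant. On $S_0$ the area is $O(s_0^2)$ and $\thb=O(1/s_0)$, so $N(0)\to0$. This contradicts Eq.~(\ref{final}).

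Suppose instead that the hypersurface starts from a Boyer--Lindquist sphere $r=r_0>r_+$ in a Kerr region. Our argument uses the metric only near $\cH$, so we may prolong the hypersurface into the past within that Kerr solution. It suffices to show that it reaches the past horizon without caustics. A similar property of asymptotically spherical light cones is established in Ref.~\cite{PI}.

The generator through $\vartheta=\vartheta_0$ has $p_\varphi=0$ and initially $p_\vartheta=0$. Normalize its energy to one, and let $\tau$ be the parameter with $d\tau=-d\lambda/\Gamma$ and $\tau=0$ at $r_0$. The separated geodesic equations are
\begin{gather}
r_\tau^2=\mathcal R\equiv(r^2+a^2)^2-a^2\Delta\sin^2\vartheta_0\ge r^2(r^2+a^2),\nn\\
\vartheta_{\tau\tau}=-a^2\sin\vartheta\cos\vartheta .
\end{gather}
The generator therefore crosses the past horizon with $|a|\tau<|a|/r_+\le1$. Until then, Sturm comparison gives $\partial\vartheta/\partial\vartheta_0\ge\cos(a\tau)>\cos1$ at fixed $\tau$. Moreover $|\vartheta_\tau|\le a^2\tau/2$. Since $a^2\Delta\le\mathcal R$, differentiating $\tau=\int_r^{r_0}\mathcal R^{-1/2}dr$ gives $|\partial\tau/\partial\vartheta_0|\le\tau/2$ at fixed $r$. Thus
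\be
\frac{\partial\vartheta}{\partial\vartheta_0}\Big|_r\ge\cos1-\frac14>0 .
\ee
The generators map diffeomorphically onto the angular sphere at each $r\ge r_+$, so there is no caustic. The section $r=r_+$ has $\thb=0$, and the first part of the theorem applies. This completes the proof of Theorem 2.

We can now return to the experiment of Ref.~\cite{CLS}. Its kinematic conditions constrain the energy $\delta E$ and angular momentum $\delta J$ of the body, but not its rest mass $m$. They imply $\delta J>2M\delta E$. A body falling from infinity has $\delta E\ge m$, so $\delta J/m>2M$, which is above the threshold. For matter of this kind, Theorem 1 shows that the failure of adiabaticity does not protect the third law. Deeply bound bodies with $\delta J/m<\ell_*$ can also pass the kinematic test. When they are distributed in a ring which distorts the horizon sufficiently little, Theorem 2 shows that back reaction prevents them from reaching extremality.

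\section{Conclusions}

We have determined when an axisymmetric process of small distortion can make a Kerr black hole extremal in finite time. It can if the matter is allowed an angular momentum per unit rest mass above $2M/\sqrt3$, and it cannot if that ratio is kept below this value. Both statements concern exact solutions of Einstein's equation. Below $M/\sqrt6$ no smallness assumption is needed. Equation~(\ref{cond}) thus plays for Kerr the role which the local mass-charge inequality \cite{Reall} plays for Reissner--Nordstr\"om, although no supersymmetry is involved.

The results have limits. Theorem 2 assumes that the generators meet no caustic, so it does not cover the event horizon of a general collapse. We do not claim that the constant $1/\sqrt6$ is optimal, and we have not decided the borderline case $\ell=\ell_*$. The solutions of Theorem 1 contain a dilute gas and may contain gravitational waves in addition to the ring, and we have not traced them back to past infinity.

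\end{document}
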